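\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\Zset}{\mathbf{Z}}
\newcommand{\Rset}{\mathbf{R}}
\newcommand{\Int}{\mathop{\mathrm{Int}}\nolimits}
\newcommand{\Map}{\mathop{\mathrm{Map}}\nolimits}
\newcommand{\co}{\colon\thinspace}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\title{The undecidability of the smooth embedding problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\sloppy

\begin{abstract}
We show that no algorithm decides whether a closed smooth $10$-manifold embeds in $13$-space. More generally, the embeddability of a compact smooth $n$-manifold in $m$-space, which is known to be decidable for $2m\ge3n+3$, is undecidable for $2m\le3n-3$ and $m-n\ge3$, with three possible exceptional pairs $(n,m)$. In odd codimension the manifolds can be taken to be closed. The proof expresses Diophantine equations through Hopf invariants of normal fields, the constant terms being supplied by the signature of a Seifert surface.
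\end{abstract}
\maketitle

\section{Introduction}

Haefliger \cite{hae2} reduced the problem of embedding a smooth $n$-manifold in $\Rset^m$ to equivariant homotopy theory in the metastable range
\[2m\ge3n+3.\]
\v{C}adek, Kr\v{c}\'al and Vok\v{r}\'{\i}nek \cite{ckv} gave an algorithm for the resulting homotopy problem. Hence embeddability is decidable in this range.

In the opposite direction, Manin and Weinberger \cite{m-w} proved that the embeddability of a compact smooth $n$-manifold with boundary in $\Rset^m$ is undecidable if $m-n$ is even and $11n\ge10m+1$. They deduced this from the undecidability of the immersion problem. That route is not available in odd codimension, where they showed the immersion problem to be decidable. As far as we know, in codimension at least three there has been no undecidability result for closed manifolds, and none for manifolds of odd codimension.

This leaves the following question: \textit{is the embeddability of a closed manifold decidable, and how far beyond the metastable range can an algorithm exist?} In Theorem~\ref{thm:main} we show that, if $m-n\ge3$ is odd and
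\[2m\le3n-3,\]
then no algorithm decides whether a closed $n$-manifold embeds in $\Rset^m$, except possibly for $(n,m)=(9,12)$, $(14,19)$, $(15,20)$. In Theorem~\ref{thm:even} we obtain the same range, without exceptions, for manifolds with boundary in even codimension. Thus the border of decidability for compact manifolds lies within a bounded distance of the border of the metastable range.

Our starting point is Takase's work \cite{takase1,takase2} on a Seifert surface $V^{4k}$ for a knot $F\co S^{4k-1}\hookrightarrow S^{6k}$. The outward normal field of $V$ defines an element of $\pi_{4k-1}(S^{2k})$, the homotopy group of the knot complement. Its Hopf invariant $H$ is tied to the Haefliger invariant and to the normal Pontrjagin number of the capped-off surface by
\[\Omega(F)=-\frac1{24}\bigl(-\bar p_k[\widehat V]+3H\bigr).\]
A punctured $S^{2k}\times S^{2k}$ can be embedded with $H=-8xy$ for any integers $x$ and $y$. The idea of \cite{takase2}, where $k=1$, is that $H$ can also be shifted by any prescribed amount, by adding copies of a Seifert surface of non-zero signature.

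We apply these two operations to many handles at once. The signature, which is part of the abstract manifold, gives each handle a prescribed constant. The products $xy$, which depend on the embedding, have to cancel all these constants simultaneously. This is a system of Diophantine equations. The encoding of such systems by Whitehead products is due to \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek and Wagner \cite{ckmvw}.

In \S\ref{sect:hopf} we construct embeddings from solutions, and in \S\ref{sect:closed} we recover a solution from an arbitrary embedding. Even codimensions are treated in \S\ref{sect:even}.

Manifolds and embeddings are smooth, and corners are rounded without mention. As an input to an algorithm, a manifold is given as a compact semialgebraic $C^2$-submanifold of a Euclidean space, defined over the real algebraic numbers; this determines its diffeomorphism type (cf.\ \cite{m-w}). A \textit{handlebody} has a single $0$-handle, and we identify it up to homotopy with the CW complex having one cell for each handle. The \textit{double} of $W$ is $\partial(W\times I)$.

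Homology and cohomology have integer coefficients. We write $[\ ,\ ]$ for the Whitehead product and $\iota$ for the generator of $\pi_{2k}(S^{2k})$.

\section{Normal fields along handles and their Hopf invariants}\label{sect:hopf}

Let $K$ be a finite CW complex with one $0$-cell, equipped with an oriented vector bundle of rank $q\ge3$. We denote by $S(K')$ its sphere bundle over a subcomplex $K'$. We first describe a homotopy model for the complement of a submanifold with this normal bundle.

\begin{defn}\label{def:ext}
A \textit{formal exterior} of $K$ is a map $f\co S(K)\to C$ built cell by cell as follows. Over the $0$-cell it is the identity of $S^{q-1}$. Suppose that $f'\co S(K')\to C'$ has been built and that $K''=K'\cup e^r$. Lift the characteristic map of $e^r$ to $s\co D^r\to S(K'')$. We require $f'\circ s|_{\partial D^r}$ to be null-homotopic, and choose an extension $g\co D^r\to C'$ of it. Then $C''$ is obtained by attaching $S(K'')$ to $C'$ along
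\[f'\cup g\co S(K')\cup s(D^r)\to C',\]
and $f''\co S(K'')\to C''$ is the natural map.
\end{defn}

We have $C''=C'\cup e^{r+q-1}$. Hence $C$ is simply connected, and induction with the five lemma shows that
\begin{equation}\label{eq:mv}
\widetilde H_*(S(K))\to\widetilde H_*(K)\oplus\widetilde H_*(C)
\end{equation}
is an isomorphism.

\begin{defn}\label{def:hopf}
We call $\Theta(e^r):=[f'\circ s|_{\partial D^r}]\in\pi_{r-1}(C')$ the \textit{Hopf class} of the cell $e^r$.
\end{defn}

The Hopf class is additive in the following sense. If $K$ is obtained from $K'$ by attaching $r$-cells with $r\ge3$, it is given by the composition
\[\pi_r(K,K')\cong\pi_r(S(K),S(K'))\to\pi_{r-1}(S(K'))\to\pi_{r-1}(C').\]
Since $C'$ is simply connected, this descends to a homomorphism $\Theta\co H_r(K,K')\to\pi_{r-1}(C')$.

\subsection{An embedding theorem for doubles}

We use the following form of Haefliger's theorem.

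\begin{thm}[\cite{hae1}, see also \cite{hudson}]\label{thm:hae}
Let $\varphi$ be a map from $S^r$ or $D^r$ to a compact $m$-manifold $Q$. In the second case, assume that it embeds $\partial D^r$ in $\partial Q$.

\textup{(a)} If $2m\ge3r+3$ and $\varphi$ is $(2r-m+1)$-connected, then $\varphi$ is homotopic, relative to the boundary, to a neat embedding.

\textup{(b)} If $2m\ge3r+4$ and $\varphi$ is $(2r-m+2)$-connected, then any two such embeddings are ambient isotopic relative to $\partial Q$.
\end{thm}

\begin{prop}\label{prop:double}
Let $W^n\subset S^m$ be an oriented handlebody of codimension $q\ge3$ whose handles have index at most $d$, where
\[2d\le m+q-3\quad\text{and}\quad3d+4\le2m.\]
If $W$, with its normal bundle, has a formal exterior, then the double of $W$ embeds in $S^m$.
\end{prop}

\begin{proof}
Let $W_0\subset W_1\subset\cdots$ be obtained by adding one handle at a time, and let $f_i\co S(W_i)\to C_i$ be the stages of the formal exterior. We construct neat submanifolds $V_i\subset D^{m+1}$, with exteriors $X_i$, such that $M_i:=\partial V_i$ contains $W_i$ and
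\begin{enumerate}
\item[(i)] $(V_i,W_i)$ is diffeomorphic to $(W_i\times I,W_i\times0)$;
\item[(ii)] there is a homotopy equivalence $\phi_i\co C_i\to X_i$ such that $\phi_i\circ f_i$ is homotopic to the inclusion $S(W_i)\subset X_i$.
\end{enumerate}
The last $M_i$ is then the required double. For $V_0$ we take an unknotted disc. Suppose that $V_i$ has been constructed, and let $r\le d$ be the index of the next handle.

Fix a thin tubular neighbourhood of $V_i$. Let $Y=X_i\cap S^m$ be the exterior of $M_i$, and let $E\supset Y$ be the closed complement in $S^m$ of the normal disc bundle of $W_i$. By general position, $X_i$ and $Y$ are $(q-2)$-connected and $E$ is $(m-d-2)$-connected. By (i), the tubular neighbourhood deformation retracts onto its intersection with $X_i\cup E$. Hence $X_i\cup_YE$ is contractible, so that $\widetilde H_*(Y)\cong\widetilde H_*(X_i)\oplus\widetilde H_*(E)$. The homology of $X_i\wedge E$ vanishes below degree $(q-1)+(m-d-1)$. Therefore
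\begin{equation}\label{eq:conn}
Y\to X_i\times E
\end{equation}
is $(m+q-d-3)$-connected, and in particular $r$-connected.

Prolong the core of the next handle through a collar of $\partial W_i$, to a disc $D$ bounded by a sphere $\Sigma\subset\Int W_i$. Regard the lift $s$ of Definition~\ref{def:ext} as a normal field of $W$ near $D$. Push the interior of $D$ off $W$ along $s$. This gives a dome $\Delta$ which meets $W$ only along $\Sigma$, and there perpendicularly. Its part $\Delta_0=\Delta\cap E$ is a disc bounded by $s(\Sigma)\subset\partial Y$. The disc $\Delta_0$ may meet $M_i$, and we now remove these intersections.

By (ii), the extension $g$ chosen in the formal exterior gives a null-homotopy $\bar g$ of $s(\Sigma)$ in $X_i$. Since \eqref{eq:conn} is $r$-connected, $s(\Sigma)$ bounds a singular disc $\Delta_0'$ in $Y$ which is homotopic, relative to the boundary, to $\bar g$ in $X_i$ and to $\Delta_0$ in $E$. As $2r-m+1\le q-2$, Theorem~\ref{thm:hae}(a) allows us to take $\Delta_0'$ embedded in $Y$. As $2r-m+2\le m-d-2$, Theorem~\ref{thm:hae}(b) gives an isotopy of $S^m$, supported in $E$, which carries $\Delta_0'$ to $\Delta_0$. Extend it over $D^{m+1}$ and move $V_i$ by it. Now (i) and (ii) still hold, $\Delta$ meets $M_i$ only along $\Sigma$, and $\Delta_0$ represents $\bar g$.

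A neighbourhood of $D$ in $W$, moving along $s$, sweeps out an $(n+1)$-manifold. In it, thicken $\Delta$ to a thin $r$-handle $h$ attached to $M_i$. Add a collar $S^m\times I$ to $D^{m+1}$, and let $V_{i+1}$ be the union of $V_i$ with the trace, in this collar, of the ambient surgery along $h$.

The sphere $\Sigma$ is parallel to the attaching sphere of the handle of $W_{i+1}$ and carries the same framing, stabilised by the collar direction. Hence $V_{i+1}\cong W_{i+1}\times I$. Here $W_{i+1}\times0$ corresponds to the union $W^*$ of the upper face of $h$ and of $W_i$ with a collar removed. This union is a graph, in the direction $s$, over a shrunken copy of $W_{i+1}$. After an ambient isotopy we therefore have $W^*=W_{i+1}$, and (i) holds for $i+1$.

The push-off along $s$ of the core of the new handle of $W^*$ is a parallel copy of $\Delta_0$ lying outside $M_i\cup h$. Together with the sphere bundle over the shrunken $W_i$, it can be slid through the collar $S^m\times I$ into $X_i$ without meeting the trace. Thus the inclusion $S(W_{i+1})\subset X_{i+1}$, restricted to $S(W_i)\cup s(D^r)$, is homotopic to $\phi_i\circ(f_i\cup g)$. Consequently $\phi_i$ extends to $\phi_{i+1}\co C_{i+1}\to X_{i+1}$ with $\phi_{i+1}\circ f_{i+1}$ homotopic to the inclusion. The Mayer--Vietoris sequence of $D^{m+1}$ shows that \eqref{eq:mv} also holds with $X_{i+1}$ in place of $C_{i+1}$. So $\phi_{i+1}$ is a homology equivalence of simply connected spaces, and (ii) follows.
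\end{proof}

\subsection{A construction from a Seifert surface}

For a bundle of rank $2k+1$ over $S^{4k}$, the Hopf class of the top cell lies in $\pi_{4k-1}(S^{2k})$. We use the signature of a Seifert surface to make it non-zero.

\begin{prop}\label{prop:block}
For each $k\ge1$ there are an integer $N\ne0$ and a handlebody $P^{4k+2}\subset\Rset^{6k+3}$, consisting of a $0$-handle and a $4k$-handle, whose normal bundle $\nu_P$ has Hopf class $N[\iota,\iota]$. Moreover $p_k(\nu_P)=\pm8N\mu$, where $\mu$ generates $H^{4k}(P)$.
\end{prop}

\begin{proof}
There is a compact parallelisable $V^{4k}\subset S^{4k+1}$ of non-zero signature whose boundary is diffeomorphic to $S^{4k-1}$. For $k=1$ take the punctured Kummer surface (see \cite[\S4]{takase2}). For $k\ge2$ take a boundary connected sum of suitably many Milnor fibres of $z_0^3+z_1^5+z_2^2+\dots+z_{2k}^2$ (see \cite{k-m,milnor}).

Attach a $4k$-handle to $D^{4k+2}$ along $\partial V$, and call the result $P$. The union $\widehat V$ of the core with $V$, pushed into the ball, has trivial normal bundle in $P$. It is almost parallelisable, so $p_k(\widehat V)\ne0$ by the signature theorem. Hence $p_k(TP)\ne0$.

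For $t\ge1$, take the boundary connected sum of $t$ copies of $P$, slide the first $4k$-handle once over each of the others, and discard the others. Call the result $tP$. Its inclusion in the sum is, up to homotopy, the pinch map $S^{4k}\to\bigvee S^{4k}$. Thus passing to $tP$ multiplies the classes of bundles by $t$. We replace $P$ by such a multiple three times.

First, $\pi_{4k-1}(SO(2k+1))\to\pi_{4k-1}(SO)$ has finite cokernel. So we may assume that the stable normal bundle of $P$ is represented by a bundle $\nu_P$ of rank $2k+1$. Its disc bundle is a parallelisable $(6k+3)$-manifold, homotopy equivalent to $S^{4k}$, with simply connected boundary. By Theorem~\ref{thm:hae}(a) and the $h$-cobordism theorem, it is the disc bundle of a stably trivial bundle $\xi$ of rank $2k+3$ over $S^{4k}$.

Secondly, passing to $tP$ replaces $\xi$ by $t\xi$. Indeed, in the boundary connected sum of $t$ disc bundles, the new zero section is isotopic to the connected sum of the old ones by Theorem~\ref{thm:hae}(b). The kernel of $\pi_{4k-1}(SO(2k+3))\to\pi_{4k-1}(SO)$ is finite, so we may assume that $\xi$ is trivial. Then $P\subset S^{4k}\times D^{2k+3}\subset\Rset^{6k+3}$ with normal bundle $\nu_P$.

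Thirdly, $[\iota,\iota]$ generates a subgroup of finite index in $\pi_{4k-1}(S^{2k})$. So we may assume that the Hopf class is $N[\iota,\iota]$ for some integer $N$.

The $4k$-skeleton of $S(P)$ is the mapping cone of this class, whose Hopf invariant is $\pm2N$. Hence a generator $x\in H^{2k}(S(P))$ satisfies $x^2=\pm2N\mu$. The vertical tangent bundle of $S(P)$ has Euler class $\pm2x$, and the square of this class is $p_k(\nu_P)$. Thus $p_k(\nu_P)=\pm8N\mu$. Since $p_k(TP)\ne0$, we have $N\ne0$.
\end{proof}

\subsection{Handlebodies with given Hopf classes}\label{subsect:W}

Consider a system of linear equations with integer coefficients
\begin{equation}\label{eq:system}
\omega_l(Z):=\sum_{i,j=1}^{t}\omega_{lij}Z_{ij}=c_l\qquad(l=1,\dots,L)
\end{equation}
for an integer matrix $Z$. Fix integers $k\ge1$ and $1\le\beta<2k$, and put
\[T=S^1\times S^\beta,\qquad d=4k+1+\beta,\qquad
\rho=\begin{cases}2&(\beta=1),\\1&(\beta>1).\end{cases}\]
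Let $U_j\subset\Rset^{j+1}$ be a ball with $t$ holes, regarded as a handlebody with $t$ handles of index $j$. For $n\ge d+2$, let $\widehat W$ be the boundary connected sum of the following $n$-manifolds, with their product handle decompositions:
\begin{enumerate}
\item[(A)] $T\times P\times D^{n-d-2}$;
\item[(B)] $U_{2k+1}\times U_{2k+\beta}\times D^{n-d-2}$;
\item[(C)] four manifolds $S^j\times D^{n-j}$, with $j=2k$, $2k+1$, $2k+\beta$, $2k+1+\beta$;
\item[(D)] $L$ copies of $S^d\times D^{n-d}$.
\end{enumerate}
Since $T\times\Rset$ embeds in $\Rset^{\beta+2}$, we can embed $\widehat W$ in $\Rset^{n+2k+1}$ so that its normal bundle is the pull-back of $\nu_P$ on (A) and is trivial on the other summands.

Let $a$, $b$, $\mu$ be the generators of the cohomology of (A), of degrees $1$, $\beta$, $4k$. Let $u_i$, $v_j$ be those of (B), of degrees $2k+1$, $2k+\beta$. The top cells of $\widehat W$ have dimension $d$. They are a cell $z$ dual to $ab\mu$, cells $e_{ij}$ dual to $u_iv_j$, and the cells $\delta_l$ of (D). Let $W'$ be the union of the handles of index less than $d$. Slide each handle $\delta_l$ over the handles $z$ and $e_{ij}$ until it represents
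\begin{equation}\label{eq:zeta}
\zeta_l=\delta_l+c_lz+2N\sum_{i,j}\omega_{lij}e_{ij}.
\end{equation}
We define $W\subset\widehat W$ to be the union of $W'$ and these $L$ handles. Note that $W$ is constructed from the coefficients of \eqref{eq:system} alone.

\begin{prop}\label{prop:formal}
If \eqref{eq:system} has an integer solution of rank at most $\rho$, then $W$ has a formal exterior.
\end{prop}

\begin{proof}
We build a formal exterior of $W'$ and compute the Hopf classes of the top cells of $\widehat W$. The letter $C$ denotes the target at the current stage.

Over $T$ the bundle is trivial. Constant lifts and constant extensions give the quotient map $f\co T\times S^{2k}\to C=T_+\wedge S^{2k}$. For $\tau\in\{1,a,b,ab\}$, let $p_\tau\co T_+\to S^{|\tau|}$ be the projection or collapsing map which represents $\tau$. The sum of the maps $\Sigma^{2k}p_\tau$ is a homotopy equivalence from $C$ to a wedge of four spheres. Its inverse consists of classes $\gamma_\tau\in\pi_{2k+|\tau|}(C)$, where $\gamma_1$ is the class of the fibre. The adjoint of $f$ is therefore
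\[\lambda=\sum_\tau\lambda_\tau\in\pi_{2k}(\Map(T,C)),\]
with $\lambda_\tau$ adjoint to $\gamma_\tau\circ\Sigma^{2k}p_\tau$.

Next add the four spheres of (C). The bundle is trivial over them, so the extension $g$ may represent any homotopy class. Choose $g=\gamma_\tau$ for the sphere of dimension $2k+|\tau|$. Then $f$ maps $S^{2k+|\tau|}\times S^{2k}$ to $C$ with axes $\gamma_\tau$ and $\gamma_1$. From now on, therefore,
\begin{equation}\label{eq:kill}
[\gamma_\tau,\gamma_1]=0\quad\text{for all }\tau.
\end{equation}

Whitehead products in $\Map(T,C)$ are formed pointwise. Thus $[\lambda_\tau,\lambda_{\tau'}]$ is adjoint, up to sign, to the composition of $[\gamma_\tau,\gamma_{\tau'}]$ with the $(4k-1)$-fold suspension of
\[T_+\xrightarrow{\text{diagonal}}T_+\wedge T_+\xrightarrow{p_\tau\wedge p_{\tau'}}S^{|\tau|+|\tau'|}.\]
If $\tau$ and $\tau'$ have a letter in common, this map factors through the reduced diagonal of a sphere of positive dimension, and is null-homotopic. Together with \eqref{eq:kill}, this gives $[\lambda,\lambda]=2[\lambda_a,\lambda_b]$.

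Let $s\co D^{4k}\to S(P)$ lift the cell of $P$, so that $s|_{\partial D^{4k}}$ represents $N[\iota,\iota]$. We use $\mathrm{id}\times s$ to lift the remaining cells of (A). The map
\[f\circ(\mathrm{id}\times s)\co T\times\partial D^{4k}\to C\]
is adjoint to $N[\lambda,\lambda]$. It is therefore homotopic to a map which is constant on $(S^1\vee S^\beta)\times\partial D^{4k}$ and represents $\pm2N[\gamma_a,\gamma_b]$ on the top cell. This homotopy provides an extension over $(S^1\vee S^\beta)\times D^{4k}$, which we use to add the three corresponding cells of $W'$. We then have
\[\Theta(z)=2N\epsilon[\gamma_a,\gamma_b],\qquad\epsilon=\pm1.\]

It remains to add the spheres of (B). An integer matrix $Z$ of rank at most $\rho$ can be written as
\begin{equation}\label{eq:Z}
Z_{ij}=x_iy_j-x_i'y_j'
\end{equation}
with integers $x_i,y_j,x_i',y_j'$, where the primed terms are absent if $\beta>1$. On the spheres dual to $u_i$ and $v_j$, choose the extensions
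\[g_i=x_i\gamma_a+x_i'\gamma_b,\qquad g_j'=y_j'\gamma_a+y_j\gamma_b.\]
This completes the formal exterior of $W'$. The cell $e_{ij}$ is attached by the Whitehead product of these two spheres. Hence $\Theta(e_{ij})=\epsilon'[g_i,g_j']$, with a sign $\epsilon'$ depending only on orientation conventions. If $\beta=1$, the classes $\gamma_a$ and $\gamma_b$ have the same odd degree, so their Whitehead products are skew-symmetric. In all cases we get
\[2\Theta(e_{ij})=2\epsilon'Z_{ij}[\gamma_a,\gamma_b].\]
Since $\Theta(\delta_l)=0$, additivity gives
\[\Theta(\zeta_l)=2N\bigl(\epsilon c_l+\epsilon'\omega_l(Z)\bigr)[\gamma_a,\gamma_b].\]
Take $Z$ to be $-\epsilon\epsilon'$ times the given solution. Then all these classes vanish, and the formal exterior extends over $W$.
\end{proof}

\section{The embeddability of a closed manifold}\label{sect:closed}

Our main result is the first of the following two theorems. It will be deduced from the second.

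\begin{thm}\label{thm:main}
Let $m-n\ge3$ be odd and $2m\le3n-3$, and assume that $(n,m)$ is not $(9,12)$, $(14,19)$ or $(15,20)$. Then no algorithm decides whether a given closed connected oriented $n$-manifold embeds in $\Rset^m$.

This remains true for manifolds which immerse in $\Rset^m$, embed in $\Rset^{m+1}$, and have torsion-free homology and fundamental group $\Zset$ or $\Zset^2$.
\end{thm}

\begin{thm}\label{thm:iff}
With the notation of \S\ref{subsect:W}, assume that
\begin{equation}\label{eq:range}
n\ge4k+2\beta+3,\qquad n-6k\notin\{\beta+1,\ \beta+2,\ 2\beta+1\}.
\end{equation}
Then the double $M$ of $W$ embeds in $\Rset^{n+2k+1}$ if and only if \eqref{eq:system} has an integer solution of rank at most $\rho$.
\end{thm}

In codimension three, Theorem~\ref{thm:main} gives:

\begin{cor}
For each $n\ge10$, no algorithm decides whether a closed $n$-manifold embeds in $\Rset^{n+3}$. In particular, the least dimension of a Euclidean space in which a closed $n$-manifold embeds is not computable, even for manifolds with abelian fundamental group.
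\end{cor}

Besides \S\ref{sect:hopf}, the proofs need an identity satisfied by every embedding of odd codimension, and a form of Hilbert's tenth problem. We give these in \S\ref{subsect:formula} and \S\ref{subsect:hilbert}, and prove the theorems in \S\ref{subsect:proof}.

\subsection{A formula for the normal Pontrjagin class}\label{subsect:formula}

We follow Massey's method \cite{massey} of comparing the cohomology ring of the exterior with that of the normal sphere bundle. Let $\bar p_k$ denote the $k$-th Pontrjagin class of the stable normal bundle.

\begin{prop}\label{prop:formula}
Let $M^n\subset S^{n+2k+1}$ be closed, connected and oriented, with $k\ge1$. There are a class $w\in H^{2k}(M)$ and homomorphisms $R\co H^j(M)\to H^{j+2k}(M)$, for $j<n$, such that $R(a)+aw$ is divisible by $2$ and
\begin{equation}\label{eq:formula}
\bigl\langle abc\,\bar p_k+R(a)R(b)c+R(a)bR(c)+aR(b)R(c),[M]\bigr\rangle=0
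\end{equation}
whenever the degrees of $a$, $b$, $c$ add up to $n-4k$.
\end{prop}

\begin{proof}
Let $Y$ be the exterior of $M$, so that $\partial Y\to M$ is a $2k$-sphere bundle. Restriction to $\partial Y$ followed by integration along the fibre is an isomorphism $H^{j+2k}(Y)\to H^j(M)$ for $0\le j<n$. This follows from the exact sequence of $(S^{n+2k+1},Y)$ and the Thom isomorphism. Denote by $x_a$ the restriction to $\partial Y$ of the class corresponding to $a$. By the Leray--Hirsch theorem, $H^*(\partial Y)$ is a free $H^*(M)$-module with basis $1,x_1$. Hence $x_a=ax_1+\sigma(a)$ for some $\sigma(a)\in H^*(M)$.

The Euler class of the vertical tangent bundle has the form $e=2x_1+w$ with $w\in H^{2k}(M)$, and satisfies $e^2=\bar p_k$. Put $R(a)=2\sigma(a)-aw$, so that $2x_a=ae+R(a)$. The product $x_ax_bx_c$ extends over $Y$, and so
\[\bigl\langle(ae+R(a))(be+R(b))(ce+R(c)),[\partial Y]\bigr\rangle=0.\]
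The terms with an even power of $e$ come from $M$ and contribute nothing. The other terms give twice the left hand side of \eqref{eq:formula}.
\end{proof}

\begin{rem}
For $n=4k$ and $a=b=c=1$, the formula reads $\bar p_k+3w^2=0$. This is the relation of Bo\'echat and Haefliger \cite{boechat,b-h}, and corresponds to $\Omega=0$ in Takase's formula. It is a single quadratic equation. For $n>4k$ we obtain a system by varying $c$.
\end{rem}

\subsection{Hilbert's tenth problem}\label{subsect:hilbert}

Matiyasevich \cite{mat} proved that no algorithm decides whether a polynomial with integer coefficients has an integer zero. By introducing unknowns for intermediate products, the same holds for finite systems of equations of degree at most two.

\begin{prop}\label{prop:hilbert}
Let $\rho$ be $1$ or $2$. No algorithm decides whether a system \eqref{eq:system} has an integer solution of rank at most $\rho$.
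\end{prop}

\begin{proof}
Given equations of degree at most two in $\xi_2,\dots,\xi_t$, put $\xi_1=1$ and write them as linear equations in $Z_{ij}=\xi_i\xi_j$. Add the equations $Z_{11}=1$ and $Z_{1i}=Z_{i1}$. A matrix satisfying the added equations has rank one exactly when $Z_{ij}=Z_{1i}Z_{1j}$ for all $i,j$. This settles the case $\rho=1$.

For $\rho=2$, add a row and a column, with equations requiring their common entry to be $1$ and their other entries to be $0$. This raises the rank of every solution by one.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:main} and \ref{thm:iff}}\label{subsect:proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
Put $q=2k+1$ and $m=n+q$. The inequality in \eqref{eq:range} is equivalent to $2d\le m+q-3$. It also gives $2m\ge12k+4\beta+8\ge3d+4$. Hence, if there is a solution of rank at most $\rho$, then $M$ embeds in $\Rset^m$ by Propositions~\ref{prop:formal} and \ref{prop:double}.

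Conversely, suppose that $M$ is embedded in $\Rset^m$ in any way. We first show that
\begin{equation}\label{eq:ann}
a\cdot H^{2k+\beta}(M)=0,\qquad b\cdot H^{2k+1}(M)=0.
\end{equation}
Identify $B=H^*(W)$ with a subring of $H^*(M)$ by the retraction $M\to W$. Then $H^*(M)=B\oplus J$, where the ideal $J\cong H^*(W,\partial W)$ is the kernel of the restriction to $W$. Both summands are torsion-free, and the cup product pairs them perfectly by Lefschetz duality.

The ring $B$ is a quotient of $H^*(\widehat W)$. So the ideal $aB$ is concentrated in degrees $1$, $1+\beta$, $4k+1$, $d$, and the ideal $bB$ in degrees $\beta$, $1+\beta$, $4k+\beta$, $d$. Since $1\le\beta<2k$, both ideals vanish in degrees
\begin{equation}\label{eq:deg}
2k+1,\quad2k+\beta,\quad2k+1+\beta.
\end{equation}
This proves \eqref{eq:ann} on the summand $B$. By \eqref{eq:range}, $aB$ vanishes in degree $n-2k-\beta$ and $bB$ vanishes in degree $n-2k-1$. By duality, $a\cdot J^{2k+\beta}=0$ and $b\cdot J^{2k+1}=0$. Thus \eqref{eq:ann} holds.

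Now apply Proposition~\ref{prop:formula} to these classes $a$, $b$ and an arbitrary $c\in H^{n-d}(M)$. The last two terms in \eqref{eq:formula} vanish by \eqref{eq:ann}. Hence, by Poincar\'e duality,
\begin{equation}\label{eq:key}
ab\,\bar p_k+R(a)R(b)=0.
\end{equation}
We restrict this equation to $W$. There $\bar p_k=\pm8N\mu$ by Proposition~\ref{prop:block}, because the stable normal bundle does not depend on the embedding. The classes $aw$ and $bw$ restrict to zero by \eqref{eq:deg}. So there are integers $x_i,y_j,x_i',y_j'$ with
\begin{align*}
R(a)|_W&=2\Bigl(\sum x_iu_i+\sum y_j'v_j\Bigr)+\cdots,\\
R(b)|_W&=2\Bigl(\sum x_i'u_i+\sum y_jv_j\Bigr)+\cdots.
\end{align*}
The primed terms occur only if $\beta=1$. The omitted terms come from (C) and annihilate all classes of positive degree. With $Z$ as in \eqref{eq:Z}, we get $R(a)R(b)|_W=4\sum Z_{ij}u_iv_j$. Evaluating \eqref{eq:key} on the cycles \eqref{eq:zeta}, we obtain
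\[\pm8Nc_l+8N\omega_l(Z)=0\qquad(l=1,\dots,L),\]
with a sign independent of $l$. Thus $Z$ or $-Z$ is a solution of rank at most $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $m-n=2k+1$. The inequality $2m\le3n-3$ means $n\ge4k+5$. If $n\ne6k+2,6k+3$, then \eqref{eq:range} holds with $\beta=1$. If $k\ge3$, it holds for $n=6k+2$ with $\beta=2$, and for $n=6k+3$ with $\beta=3$. The remaining cases are $k=1$, $n=9$ and $k=2$, $n=14,15$, which have been excluded.

The manifold $M$ can be computed from the system \eqref{eq:system}. Indeed, $P$ and $N$ depend only on $k$, so they form a finite amount of data which can be built into the algorithm. The rest of the construction consists of products, boundary connected sums, a known number of handle slides and a doubling. Semialgebraic $C^2$ models for the arcs, collars and gluings involved exist by approximation. They can be found by enumerating candidates and testing them with Tarski's decision procedure. Any choice will do, since we have used only the homology classes \eqref{eq:zeta} of the new handles.

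By Theorem~\ref{thm:iff}, an algorithm for embeddability would therefore contradict Proposition~\ref{prop:hilbert}.

Finally, $M$ has torsion-free homology and $\pi_1(M)\cong\pi_1(T)$. It lies in $\Rset^{m+1}$ as the boundary of $W\times I$, and so has a nowhere zero normal field there. Hence it immerses in $\Rset^m$ by Hirsch's theorem \cite{hirsch}.
\end{proof}

\section{Manifolds with boundary in even codimension}\label{sect:even}

In even codimension, Manin and Weinberger \cite{m-w} obtained Diophantine equations from the relation $e^2=\bar p_k$ for the normal Euler class $e$. The handlebody $P$ allows us to use this relation close to the metastable range.

\begin{thm}\label{thm:even}
Let $m-n\ge2$ be even and $2m\le3n-3$. Then no algorithm decides whether a given compact simply connected $n$-manifold with boundary embeds in $\Rset^m$.
\end{thm}

\begin{proof}
Write $m-n=2k$, so that $n\ge4k+3$. Given a system \eqref{eq:system}, let $\widehat W\subset\Rset^{6k+3}$ be the boundary connected sum of $P$, of $U_{2k}\times U_{2k}$ and of $L$ copies of $S^{4k}\times D^2$. Its normal bundle is $\nu_P$ on $P$ and is trivial on the other summands. Define $u_i$, $v_j$ and the $4k$-cells $z$, $e_{ij}$, $\delta_l$ as in \S\ref{subsect:W}, with $z$ now dual to $\mu$. Let $W\subset\widehat W$ consist of the handles of index at most $2k$ and of $L$ handles representing
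\[\zeta_l=\delta_l+c_lz+N\sum_{i,j}\omega_{lij}e_{ij}.\]
Put $M=W\times D^{n-4k-2}$. As before, $M$ can be computed from the system. By Proposition~\ref{prop:hilbert}, it suffices to show that $M$ embeds in $\Rset^m$ if and only if there is an integer solution of rank at most one.

Given $Z_{ij}=x_iy_j$, choose a unit normal field on the $2k$-skeleton of $\widehat W$ with degrees $x_i$ and $y_j$ on the spheres dual to $u_i$ and $v_j$. The obstruction to extending it is $\pm N[\iota,\iota]$ on $z$, is $\pm Z_{ij}[\iota,\iota]$ on $e_{ij}$, and is zero on $\delta_l$. If $Z$ is a solution multiplied by a suitable sign, the obstruction vanishes on every $\zeta_l$. Then $W$ has a nowhere zero normal field. Hence $W\times I$ embeds in $\Rset^{6k+3}$, and $M$ embeds in $\Rset^m$.

Conversely, let $e$ be the normal Euler class of an embedding of $M$ in $\Rset^m$. The stable normal bundle is trivial on the $2k$-skeleton, so $e$ is zero modulo $2$. Write $e=2(\sum x_iu_i+\sum y_jv_j)$ and $Z_{ij}=x_iy_j$. Evaluating $e^2=\bar p_k=\pm8N\mu$ on $\zeta_l$ gives $8N\omega_l(Z)=\pm8Nc_l$. Thus $Z$ or $-Z$ is a solution.
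\end{proof}

\begin{rem}
For compact manifolds in a fixed codimension $q\ge3$, embeddability is thus decidable for $n\le2q-3$ and undecidable for $n\ge2q+3$, apart from the three pairs excluded in Theorem~\ref{thm:main}. We do not treat these pairs or the five intermediate values of $n$. Nor do we treat closed manifolds in even codimension: the normal Euler class of a closed oriented submanifold of $\Rset^m$ vanishes, so the argument of this section does not apply to them.
\end{rem}

\end{document}
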